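# A characterisation of $L^p$ spectral multipliers for Grushin operators of arbitrary step

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_\varkappa=-\Delta_x-|x|^{2\varkappa}\Delta_y$ on $\mathbb R^{n_1}\times\mathbb R^{n_2}$, with $n_1\ge5$ and arbitrary positive integers $n_2,\varkappa$. For $1<p<\frac{2(n_1-1)}{n_1+1}$ we prove that $F(\sqrt{G_\varkappa})$ is bounded on $L^p$ if and only if $F(|\cdot|)$ is a Fourier multiplier of $L^p(\mathbb R^{n_1+n_2})$. The main step is an endpoint local smoothing estimate for the Grushin wave equation. It also gives the weak type $(p,p)$ of Bochner–Riesz means at the critical index, and bounds for pseudo-multipliers with no regularity in the space variable.

## 1. Introduction

Bagchi, Basak, Garg and Ghosh [BBGG] obtained $L^p$, sparse and weighted bounds for Grushin pseudo-multipliers from differentiability conditions on the symbol. Like the other multiplier theorems for these operators, theirs give sufficient conditions. In this article we determine exactly which functions are $L^p$ multipliers, for an interval of exponents. We begin with the Euclidean theorem that serves as our model.

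### 1.1. Radial multipliers on the Euclidean space

Fix $\varphi\in C_c^\infty((1/2,2))$ with $\sum_{k\in\mathbb Z}\varphi(2^{-k}\lambda)=1$ for $\lambda>0$. For a function $F$ on the line, put $\widehat F(t)=\int F(\lambda)e^{-it\lambda}d\lambda$ and
$$\|F\|_{\mathcal K_p}=\big\|\langle t\rangle^{(d-1)(1/p-1/2)}\widehat F\big\|_{L^p(\mathbb R)}.$$

**Theorem 1.1** (Garrigós–Seeger [GS], Heo–Nazarov–Seeger [HNS]). *If $d\ge4$ and $1<p<\frac{2(d-1)}{d+1}$, then on $\mathbb R^d$*
$$\|F(\sqrt{-\Delta})\|_{p\to p}\sim\sup_{\tau>0}\|\varphi F(\tau\,\cdot)\|_{\mathcal K_p}.$$

The proof in [HNS] gives an endpoint local smoothing estimate, which Lee and Seeger [LS] extended to Fourier integral operators. Denson [De] proved a counterpart of Theorem 1.1 for spherical harmonics. These results concern elliptic operators.

### 1.2. Grushin multipliers

Write $z=(x,y)\in\mathbb R^{n_1}\times\mathbb R^{n_2}$, $d=n_1+n_2$, and
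$$G=G_\varkappa=-\Delta_x-|x|^{2\varkappa}\Delta_y,\qquad\varkappa\in\{1,2,\dots\}.$$
Heat kernel bounds give a multiplier theorem with more than $Q/2$ derivatives, where $Q=n_1+(\varkappa+1)n_2$; see Robinson–Sikora [RS]. For $\varkappa=1$, Martini–Sikora [MS] and Martini–Müller [MM] replaced $Q$ by $d$. In higher step, Dall'Ara and Martini did so in the plane [DM2], and for the coefficient $\sum_jx_j^{2\varkappa}$ when $n_1\ge\varkappa n_2$ [DM1].

More is known for $\varkappa=1$ and $p\le\min\{\frac{2n_1}{n_1+2},\frac{2(n_2+1)}{n_2+3}\}$. Improving on Chen–Ouhabaz [CO], Niedorf [Ni] showed that more than $d(1/p-1/2)$ derivatives suffice. Singh [Si] proved local smoothing in the dual range, with an arbitrarily small loss. On Heisenberg groups, Müller, Niedorf, Seeger and Stovall [MNSS] proved a $p$-dependent multiplier theorem and raised the questions of endpoint bounds and local smoothing. None of these theorems gives a necessary and sufficient condition.

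### 1.3. Main results

**Convention.** Throughout, $n_1\ge5$, $n_2\ge1$, $\varkappa\ge1$, and
$$p_0=\frac{2(n_1-1)}{n_1+1},\qquad q_0=p_0'=\frac{2(n_1-1)}{n_1-3},\qquad\sigma=\frac{n_1-1}2,\qquad\alpha_q=(d-1)\Big(\frac12-\frac1q\Big).$$

**Theorem 1.2.** *Let $1<p<p_0$ and let $F$ be a bounded Borel function on $(0,\infty)$. The following are equivalent, and the three corresponding norms are comparable.*

1. *$F(\sqrt{G_\varkappa})$ is bounded on $L^p(\mathbb R^d)$.*
2. *$F(\sqrt{-\Delta})$ is bounded on $L^p(\mathbb R^d)$.*
3. *$\sup_{\tau>0}\|\varphi F(\tau\,\cdot)\|_{\mathcal K_p}<\infty$.*

In this range and its dual, the algebra of $L^p$ multipliers therefore does not depend on $\varkappa$, and every $L^p$ theorem for radial Fourier multipliers transfers to $G_\varkappa$. For example, $\|F\|_{\mathcal K_p}\lesssim\|F\|_{L^2_s}$ for $s>d(1/p-1/2)$, so Niedorf's condition suffices in every step.

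The theorem rests on the following estimate.

**Theorem 1.3.** *Let $\chi\in C_c^\infty((0,\infty))$ and $W_t=e^{it\sqrt G}\chi(\sqrt G)$. For $q_0<q<\infty$,*
$$\int_{\mathbb R}\|W_tg\|_q^q\,\langle t\rangle^{-q\alpha_q}\,dt\lesssim\|g\|_q^q.$$

After rescaling, this contains local smoothing with the full gain of $1/q$ derivatives:
$$\|e^{it\sqrt G}\chi(\sqrt G/\lambda)g\|_{L^q([0,1]\times\mathbb R^d)}\lesssim\lambda^{\alpha_q-1/q}\|g\|_q,\qquad\lambda\ge1.$$

**Corollary 1.4.** *If $1<p<p_0$ and $\nu=d(\frac1p-\frac12)-\frac12$, then $(1-G/R^2)_+^\nu$ is of weak type $(p,p)$, uniformly in $R>0$.*

As in [BBGG], a pseudo-multiplier is defined by $m(z,\sqrt G)g(z)=[m(z_0,\sqrt G)g](z)\big|_{z_0=z}$.

**Corollary 1.5.** *Let $q_0<q<\infty$. If $m(z,\lambda)$ is bounded, measurable and supported in $1/2\le\lambda\le2$, then*
$$\|m(z,\sqrt G)\|_{q\to q}\lesssim\sup_{z_0}\|m(z_0,\sqrt{-\Delta})\|_{q\to q}.$$

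### 1.4. About the method and the condition $n_1\ge5$

A wave of unit energy and $y$-frequency $X^{-\varkappa}$ is trapped in $|x|\lesssim X$. In time $T$ it oscillates about $N=T/X$ times and can refocus repeatedly. We use dispersion only on time intervals of length comparable to $X$, and adding these intervals costs $N^{1/q}$.

To recover this factor, we show that a wave issued from a small ball occupies a set smaller than its Euclidean counterpart by a factor $N^{n_1-4-\epsilon}$. No explicit formula for the propagator is available when $\varkappa\ge2$. We use instead the integrability of the geodesic flow, a long-time Egorov theorem, and rotational symmetry.

The exponent $n_1-4$ is the source of the condition $n_1\ge5$. We do not claim that this condition or the exponent $p_0$ is optimal. The coefficient $\sum_jx_j^{2\varkappa}$, also allowed in [BBGG], lacks the symmetry when $\varkappa\ge2$ and is not treated.

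### 1.5. Organisation of the paper

- Section 2 introduces three semiclassical models, describes the geodesic flow, and proves the Egorov theorem.
- Section 3 gives kernel estimates for short times and the main long-time estimate, Proposition 3.2.
- Section 4 proves Theorem 1.3.
- Section 5 proves Theorem 1.2 and the corollaries.

**Notation.** We write $D=-i\nabla$, $\zeta=(\xi,\eta)$ and $\langle t\rangle=(1+|t|^2)^{1/2}$. Euclidean balls are denoted by $\mathbb B$, and balls of the control distance $\varrho$ by $B$. Estimates involving $M$ hold for every $M$. For the Weyl quantisation $\mathrm{Op}=\mathrm{Op}_h^w$, the classes $S(m)$, and their composition and $L^2$ theorems, see [Zw, Chapter 4]. We write $b\in S_N$ if $|\partial^\gamma b|\lesssim_\gamma N^{|\gamma|}$ for all $\gamma$, uniformly in the parameters.

## 2. Preliminaries and basic results

### 2.1. Heat kernel bounds and finite propagation speed

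We use operators $L=-\Delta_x-V(x)\Delta_y$ with smooth radial $V$, in three models.

- **(I)** $V>0$, $V=|x|^{2\varkappa}$ for $1/4\le|x|\le4$, and $V$ is constant for large $x$.
- **(II)** $V=|x|^{2\varkappa}$ on a fixed large ball, $V>0$ away from $0$, and $V$ is constant for large $x$.
- **(III)** $V=|x|^{2\varkappa}$, so that $L=G$.

By [RS], in each model the control distance is doubling, the heat kernel has Gaussian upper bounds, and $\cos(t\sqrt L)$ has kernel supported in $\varrho\le|t|$. Also $\varrho(z,z')\ge|x-x'|$. For $G$, the ball $B(z,R)$ lies in the box $\mathbb B(x,R)\times\mathbb B(y,R(R+|x|)^\varkappa)$, which has comparable volume.

We need two standard consequences; see [DOS]. If $\psi$ is an even Schwartz function, the kernel of $\psi(h\sqrt L)$ is bounded by $C|B(z,h)|^{-1}\langle\varrho(z,z')/h\rangle^{-M}$, where $C$ is a Schwartz seminorm of $\psi$. If $\chi\in C_c^\infty((0,\infty))$, then
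$$\Big\|\Big(\sum_k|\chi(2^{-k}\sqrt G)f|^2\Big)^{1/2}\Big\|_r\lesssim\|f\|_r,\qquad1<r<\infty.\tag{2.1}$$

Fourier inversion gives
$$e^{is\sqrt L}\chi(h\sqrt L)=\frac1{\pi h}\int\widehat\chi\Big(\frac{u-s}h\Big)\cos(u\sqrt L)\,du.\tag{2.2}$$
For bounded $s$, smoothly restricting this integral to $|u-s|\le1/4$ changes it by $O(h^M)$ on every $L^r$, $1\le r\le\infty$. This will let us replace $G$ locally by (I) or (II).

### 2.2. Semiclassical cut-offs

Let $0<h\le1$ and $a(z,\zeta)=|\xi|^2+V(x)|\eta|^2$. A *cut-off* is an operator
$$A=\chi(h\sqrt L)\beta(hD_y),$$
where $\chi\in C_c^\infty((0,\infty))$, $\beta\in C_c^\infty(\mathbb R^{n_2})$ is radial, and both take values in $[0,1]$. In (III) we require $0\notin\operatorname{supp}\beta$. In (I), ellipticity allows us to omit $\beta$.

Given $A$, choose cut-offs $\tilde A$ and $A^\sharp$ whose defining functions equal $1$ near the supports of those of $A$ and $\tilde A$ respectively. We take these supports to be intervals, balls or annuli. Put
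$$P=h\sqrt L\,A^\sharp,\qquad U_s=e^{is\sqrt L}A=e^{isP/h}A.$$

We use the semiclassical functional calculus [DS, Chapter 8]. If a real $h$-independent symbol $a\in S(m)$ satisfies $|a+i|\gtrsim m$, and $f\in C_c^\infty$, then $f(\mathrm{Op}(a))$ has symbol in $S(m^{-M})$. This symbol has an expansion $f(a)+h^2f_2+h^3f_3+\cdots$, with all terms supported in $a^{-1}(\operatorname{supp}f)$.

To apply this, replace $|\eta|^2$ outside $\operatorname{supp}\beta^\sharp$ by a bounded smooth function, bounded below in (III). Take $m=\langle\xi\rangle^2$ in (I) and (II), and $m=\langle\xi\rangle^2+\langle x\rangle^{2\varkappa}$ in (III). It follows that cut-offs and $P$ have $y$-independent symbols in $S(1)$. These symbols decay rapidly in $\zeta$, and in (III) also in $x$. The symbol of $P$ is
$$\mathsf p=\mathsf p_0+O(h^2),\qquad\mathsf p_0=\sqrt a\,\chi^\sharp(\sqrt a)\beta^\sharp(\eta).$$
Let $\Phi_s$ be the Hamiltonian flow of $\mathsf p_0$.

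The kernel of a cut-off is $O(h^{-d}\langle(z-z')/h\rangle^{-M})$, with an extra factor $\langle x'\rangle^{-M}$ in (III). Let $N\ge1$ and $|s|\le N$. By Duhamel's formula, any $k$-fold commutator of $e^{isP/h}$ with the operators $z_j$ and $hD_j$ is $O(N^k)$ on $L^2$. In particular,
$$\|\langle(z-z_0)/N\rangle^Me^{isP/h}f\|_2\lesssim\|\langle z-z_0\rangle^Mf\|_2.\tag{2.3}$$

### 2.3. The geodesic flow

Let $\phi_t$ be the Hamiltonian flow of $H=|\xi|^2+|x|^{2\varkappa}$. The next lemma uses Sommerfeld's contour integral method. It matters that the lemma includes the circular and the radial orbits.

**Lemma 2.1.** *There are smooth first integrals $\mathcal T>0$ and $\Theta\in\mathfrak{so}(n_1)$ on $\mathbb R^{2n_1}\setminus\{0\}$ such that $\phi_{\mathcal T}(x,\xi)=(e^\Theta x,e^\Theta\xi)$.*

*Proof.* Put $\ell=|x\wedge\xi|$ and $\rho=|x|^2$. Along an orbit,
$$\dot\rho^2=16\,\mathcal Q(\rho),\qquad\mathcal Q(\rho)=H\rho-\rho^{\varkappa+1}-\ell^2.$$
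By strict concavity, $\mathcal Q$ has exactly two zeros $\rho_-\le\rho_+$ in $[0,\infty)$, counted with multiplicity. Let $\Gamma$ be a contour around $[0,\rho_+]$ enclosing no other complex zero. Then $\sqrt{\mathcal Q}$ is single-valued on $\Gamma$. Define
$$\mathcal T=\oint_\Gamma\frac{d\rho}{2\sqrt{\mathcal Q}},\qquad\gamma=\oint_\Gamma\frac{d\rho}{\rho\sqrt{\mathcal Q}},\qquad\Theta=\gamma\,(\xi x^{\mathsf T}-x\xi^{\mathsf T}),$$
with the branch for which $\mathcal T>0$. At a double zero, $\mathcal T$ is given by a non-zero residue. Locally $\Gamma$ can be kept fixed, so $\mathcal T$ and $\gamma$ are analytic functions of the polynomials $H$ and $\ell^2$. Thus $\mathcal T$ and $\Theta$ are smooth first integrals.

Suppose $0<\rho_-<\rho_+$. Then $\mathcal T$ is twice the period of $\rho$. The orbit is planar, and its polar angle has derivative $2\ell/\rho$. In time $\mathcal T$ the angle advances by $\ell\oint d\rho/(\rho\sqrt{\mathcal Q})$, taken around $[\rho_-,\rho_+]$ only. Since $\sqrt{\mathcal Q(0)}=\pm i\ell$, the residue theorem shows that this equals $\ell\gamma\pm2\pi$. The identity follows on a dense set, and by continuity everywhere. ∎

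### 2.4. Egorov's theorem for long times

That integrability extends Egorov's theorem to polynomially long times goes back to Bouzouina and Robert [BR]. We need the following precise bounds.

**Proposition 2.2.** *Consider model (III), or model (II) with $N$ fixed. Let $1\le N\le h^{-1/3}$ and $|s|\le N$. Then the first derivatives of $\Phi_s$ belong to $N S_N$, and*
$$e^{isP/h}z_je^{-isP/h}=\mathrm{Op}(z_j\circ\Phi_s+e_j),\qquad e_j\in hN^2S_N.$$

*Proof.* **Step 1: the classical flow.** Consider (III) and write $v=(x,\xi,\eta)$. Choose compact intervals $J,J'\subset(0,\infty)$ so that the invariant set $\mathcal O=\{a\in J,\ |\eta|\in J'\}$ is a neighbourhood of $\operatorname{supp}\mathsf p_0$. Outside that support, $\Phi_s$ is the identity.

By Lemma 2.1 and rotation invariance, $\Psi(u,w)=e^{-u\Theta(w)}\phi_{u\mathcal T(w)}(w)$ is smooth and $1$-periodic in $u$. Moreover,
$$\phi_t(w)=e^{t\Theta/\mathcal T}\Psi(t/\mathcal T,w).$$
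Since $\mathsf p_0$ is a function of $(a,\eta)$, the point $(x,\xi/|\eta|)$ follows $\phi$ at a speed that is a smooth first integral. All derivatives of the exponential map on $\mathfrak{so}(n_1)$ are bounded. Hence
$$v\circ\Phi_s=\mathcal J(v,s\,\Xi(v)),\tag{2.4}$$
where $\Xi$ is a smooth first integral with values in $\mathfrak k=\mathbb R\times\mathfrak{so}(n_1)$, and $\mathcal J:\mathcal O\times\mathfrak k\to\mathcal O$ has bounded derivatives of all orders.

Along the flow of $a$ we have $\dot y=2V\eta$ and $\frac d{dt}(x\cdot\xi)=2a-2(\varkappa+1)V|\eta|^2$. Consequently, along $\Phi_s$ the derivative of
$$y+\frac{(x\cdot\xi)\,\eta}{(\varkappa+1)|\eta|^2}\tag{2.5}$$
is a smooth first integral.

Call a function on $\mathcal O$ *tame* if it has the form $b(v,t_1\Xi(v),\dots,t_l\Xi(v))$, where $l$ is bounded, $|t_i|\le N$, and each derivative of $b$ is uniformly bounded. Tame functions satisfy the $S_N$ estimates. They are preserved by sums, products and $N^{-1}\partial$. By (2.4) and the invariance of $\Xi$, they are also preserved by composition with $\Phi_s$, with no loss in $N$. By (2.4) and (2.5), the first derivatives of $\Phi_s$ are $N$ times tame functions. This proves the first assertion.

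In (II) with $N$ fixed, the same properties hold with "tame" meaning bounded in $C_b^\infty$.

**Step 2: quantum corrections.** Define $\mathcal L$ by $\frac ih[P,\mathrm{Op}(b)]=\mathrm{Op}(\{\mathsf p_0,b\}+\mathcal Lb)$. The Moyal expansion gives $\mathcal L\sim\sum_{k\ge2}h^k\mathcal L_k$. Here $\mathcal L_k$ is a differential operator of order at most $k+1$, without a term of order zero. Its coefficients are independent of $y$, and in (III) they are supported in $\mathcal O$. With $\mathcal H_sB=e^{isP/h}Be^{-isP/h}$, Duhamel's formula reads
$$\mathcal H_s\mathrm{Op}(b)=\mathrm{Op}(b\circ\Phi_s)+\int_0^s\mathcal H_{s-s_1}\mathrm{Op}\big(\mathcal L(b\circ\Phi_{s_1})\big)\,ds_1.$$

Iterate this, starting from $b=z_j$. By Step 1, all correction terms are integrals of multiples of tame functions. Each application of $h^k\mathcal L_k$, together with its time integration, costs
$$h^kN^{k+2}\le(hN^2)^k\le h^{k/3}.$$
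The Moyal remainders obey the corresponding $S_N$ bounds.

For any $K$, finitely many iterations therefore express $\mathrm{Op}(e_j)$ as an operator with symbol in $hN^2S_N$, plus integrals of total size $O(h^K)$ of operators $\mathcal H_{s'}\mathrm{Op}(b')$ with $b'\in S_N$. The $k$-fold commutators of this remainder with $z_i$ and $hD_i$ are $O(h^KN^k)$ on $L^2$. By Beals's theorem [Zw, §8.1], the derivatives of order $k$ of its symbol are $O(h^{K-C(k+d)})$. Choosing $K$ large for each $k$ finishes the proof. ∎

## 3. Kernel estimates

### 3.1. For short times

**Lemma 3.1.** *In each model and for each cut-off, there is $s_0\in(0,1/4]$ such that, for $|s|\le s_0$,*
$$|U_s(z,z')|\lesssim h^{-d}\langle s/h\rangle^{-\sigma},\qquad|U_s(z,z')|\lesssim h^{-d}\Big\langle\frac{z-z'}h\Big\rangle^{-M}\ \text{ if }|z-z'|\ge C|s|.\tag{3.1}$$
*In model (I),*
$$|U_s(z,z')|\lesssim h^{-d}\langle s/h\rangle^{-(d-1)/2}\Big\langle\frac{\varrho(z,z')-|s|}h\Big\rangle^{-M}.\tag{3.2}$$

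*Proof.* The WKB construction [Zw, §10.2] represents the kernel as
$$(2\pi h)^{-d}\int e^{i((z-z')\cdot\zeta+s\psi(s,z,\zeta))/h}\,b(s,z,\zeta;h)\,d\zeta.$$
The amplitude is bounded in $S(1)$ and supported where $a\sim|\zeta|\sim1$ and $\mathsf p_0=\sqrt a$. The function $\psi$ is homogeneous of degree one in $\zeta$, and $\psi=\sqrt a+O(s)$ in $C^\infty$. The error has kernel $O(h^M\langle z-z'\rangle^{-M})$, by Duhamel's formula, (2.3), and composition with $\tilde A$ on both sides.

For $|z-z'|\ge C|s|$, integrate by parts. Otherwise, note that
$$\partial_\xi^2\sqrt a=a^{-1/2}(I-\xi\xi^{\mathsf T}/a)$$
equals $a^{-1/2}I$ on $\xi^\perp$. After a finite partition of unity, stationary phase in $n_1-1$ of the $\xi$ variables, with parameter $|s|/h$, gives (3.1).

Estimate (3.2) is the classical bound for a Riemannian wave kernel; see [So]. Assume $|s|\ge h$ and $|z-z'|\lesssim|s|$, and use polar coordinates $\zeta=\tau\omega$ with $a(z',\omega)=1$. If $|z-z'|\ll|s|$, integrate by parts in $\tau$. Otherwise the phase has two non-degenerate critical points in $\omega$, with critical values comparable to $\tau(s\pm\varrho(z,z'))$. Apply stationary phase in $\omega$ and then integrate by parts in $\tau$. ∎

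### 3.2. For long times

**Proposition 3.2.** *Consider model (III), or model (II) with $N$ fixed. For $N\ge1$, $|s|\le N$, $h\le r\le2$, $z_0\in\mathbb R^d$ and $\epsilon>0$,*
$$\|U_sg\|_{L^2(\mathbb B(z_0,r))}^2\lesssim_\epsilon r\,N^{n_2+3+\epsilon}\|g\|_\infty^2.\tag{3.3}$$
*In (II), if $\sqrt r\lesssim\theta\lesssim1$ and the $y$-frequencies of $g$ lie in $\{|h\eta|\le\theta\}$, the right side can be multiplied by $\theta^{n_2}$.*

*Proof.* By duality we estimate $\|U_s^*f\|_1$, where $f$ is supported in $\mathbb B(z_0,r)$ and $\|f\|_2=1$.

**Step 1: reductions.** The kernel bound for $\tilde A$, the Cauchy–Schwarz inequality and (2.3) give
$$\|\tilde Ae^{-isP/h}f_1\|_1\lesssim N^{n_2/2}\|\langle z-z_0\rangle^df_1\|_2\tag{3.4}$$
for every $f_1$. In (III), this uses the decay of the kernel in $x$. Taking $f_1=Af$ proves (3.3) when $N^3r\ge r_0$, for any fixed $r_0>0$. In (II) that case has $\theta\sim1$. So we assume $N^3r\le r_0$, with $r_0$ small. Proposition 2.2 then applies.

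Put $\delta=\sqrt r$ and $\phi(\zeta)=\tilde\chi(\sqrt{a(z_0,\zeta)})\tilde\beta(\eta)$. This function is supported in $|\zeta|\sim1$. It equals $1$ near the essential support of the symbol of $A$ over $\mathbb B(z_0,2r_0)$. By (3.4), we may replace $f$ by $\phi(hD)f$, with an error $O(h^M)$.

Following Seeger, Sogge and Stein [SSS], split $\phi=\sum_\nu\phi_\nu$ by a homogeneous partition of unity into $O(\delta^{1-d})$ sectors of aperture $\delta$. Choose $\omega_\nu\in\operatorname{supp}\phi_\nu$, and set
$$f_\nu=\phi_\nu(hD)f,\qquad u_\nu=e^{-isP/h}f_\nu,\qquad(z_\nu,\zeta_\nu)=\Phi_s(z_0,\omega_\nu).$$
Then $|\zeta_\nu|\sim1$. As $A$ is bounded on $L^1$, it suffices to estimate $\|\sum u_\nu\|_1$.

**Step 2: localisation of $u_\nu$.** Define
$$w_\nu(z)=1+\frac{|z-z_\nu|}{N\delta}+\frac{|\zeta_\nu\cdot(z-z_\nu)|}{N^2\delta^2}.$$
We claim that for each $M$,
$$\|w_\nu^Mu_\nu\|_2\lesssim c_\nu,\qquad\sum_\nu c_\nu^2\lesssim1.\tag{3.5}$$

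Use orthogonal coordinates $z=(z_\parallel,z_\perp)$ centred at $z_0$, with first axis along $\omega_\nu$, and put $\Lambda=(z,\zeta_\perp)$. Choose $\psi(\zeta_\parallel)$, bounded in $C_c^\infty$, equal to $1$ on a fixed neighbourhood of the projection of $\operatorname{supp}\phi_\nu$. We can arrange that $\mathsf p_0=\sqrt a$ near the segment $\{\Lambda=0,\ \zeta_\parallel\in\operatorname{supp}\psi\}$.

Near this segment, $\Phi_s$ is homogeneous and preserves the form $\zeta\cdot dz$. On the segment, therefore, $z\circ\Phi_s=z_\nu$ and $\zeta_\nu\cdot d(z\circ\Phi_s)=\omega_\nu\cdot dz$. Taylor's formula in $\Lambda$ and Proposition 2.2 give, for $\zeta_\parallel\in\operatorname{supp}\psi$,
$$z\circ\Phi_s-z_\nu=N\sum_ib_i\Lambda_i,\qquad\zeta_\nu\cdot(z\circ\Phi_s-z_\nu)=\omega_\nu\cdot z+N^2\sum_{i,j}b_{ij}\Lambda_i\Lambda_j,\tag{3.6}$$
with $b_i,b_{ij}\in S_N$.

Let $l$ be a component of $(z-z_\nu)/(N\delta)$, or the function $\zeta_\nu\cdot(z-z_\nu)/(N\delta)^2$. By Proposition 2.2 and $h\le\delta^2$,
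$$e^{isP/h}\,l\,e^{-isP/h}=\mathrm{Op}(b),\qquad b-l\circ\Phi_s\in S_N.$$
Thus $\|l^Mu_\nu\|_2=\|\mathrm{Op}(b)^Mf_\nu\|_2$. The support of $1-\psi$ is separated from $\operatorname{supp}\phi_\nu$, and $N\le h^{-1/3}$. So replacing $b$ by $\psi b$ makes an error $O(h\|\langle z\rangle^Mf_\nu\|_2)$.

Now rescale:
$$Z_\parallel=\frac{z_\parallel}{Nr},\qquad Z_\perp=\frac{z_\perp}\delta,\qquad\Upsilon_\parallel=N\zeta_\parallel,\qquad\Upsilon_\perp=\frac{\zeta_\perp}\delta.$$
The semiclassical parameter becomes $h/r\le1$. Since $N^2r\le1$, symbols in $S_N$ become bounded in $S(1)$. By (3.6), $\psi b$ is bounded in $S(\langle(Z,\Upsilon_\perp)\rangle^2)$. The frequencies of $f_\nu$ satisfy $|\Upsilon_\perp|\lesssim1$, so the composition and Calderón–Vaillancourt theorems give
$$\|\mathrm{Op}(\psi b)^Mf_\nu\|_2\lesssim\|\langle Z\rangle^{2M}f_\nu\|_2.$$
The $\Upsilon$-derivatives of $\phi_\nu$ are bounded, and $Z$ is a bounded linear function of $z/r$. Commuting powers of $Z$ through $\phi_\nu(hD)$ bounds the last norm by a constant times
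$$c_\nu=\sum_{|\gamma|\le2M}\big\|\mathbf 1_{\operatorname{supp}\phi_\nu}(hD)\big[((z-z_0)/r)^\gamma f\big]\big\|_2,$$
written in the original coordinates. The sectors have bounded overlap, so (3.5) follows.

In model (II), (3.5) gives $\|u_\nu\|_1\lesssim\delta^{(d+1)/2}c_\nu$, and summation gives $O(\delta)$. Under the extra assumption on $g$, only $O(\theta^{n_2}\delta^{1-d})$ sectors contribute to $\langle g,A\sum u_\nu\rangle$, because $A$ and $P$ commute with $D_y$. This proves both assertions for (II).

**Step 3: a volume estimate.** We now consider (III), with $0<\epsilon<1/2$. Let $\Omega=\bigcup_\nu\{w_\nu\le N^\epsilon\}$. We claim that
$$|\Omega|\lesssim N^{n_2+3+4\epsilon}\,r.\tag{3.7}$$

We may suppose $y_0=0$ and $x_0\in\mathbb Re_1$. The group $K=O(n_1-1)\times O(n_2)$ fixes $z_0$ and commutes with $\Phi_s$. Each $\omega_\nu$ can be moved by $K$ into the three-dimensional space
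$$\{\xi\in\operatorname{span}(e_1,e_2),\ \eta\in\mathbb Re_1\}.$$
Among the resulting covectors choose a maximal family $\{\omega^\mu\}$ with $\delta$-separated directions. It has $O(\delta^{-2})$ members. Put $(z^\mu,\zeta^\mu)=\Phi_s(z_0,\omega^\mu)$, $\delta_1=CN^{1+\epsilon}\delta\lesssim1$, and
$$\mathcal P_\mu=\{z:|z-z^\mu|\le\delta_1,\ |\zeta^\mu\cdot(z-z^\mu)|\le\delta_1^2\}.$$

Changing the direction of $\omega^\mu$ by $O(\delta)$ changes the final point and direction by $O(N\delta)$. By (3.6), the final point moves only by $O(N^2\delta^2)$ along $\zeta^\mu$. For large $C$ it follows that $\Omega\subset\bigcup_\mu K\mathcal P_\mu$.

By symmetry, $x^\mu,\xi^\mu\in\operatorname{span}(e_1,e_2)$ and $y^\mu,\eta^\mu\in\mathbb Re_1$. Also $|x^\mu|\lesssim1$ and $|y^\mu|\lesssim N$. Thus $\mathcal P_\mu$ is invariant under $K_0=O(n_1-2)\times O(n_2-1)$, and $\zeta^\mu\cdot Yz^\mu=0$ for every $Y$ in the Lie algebra of $K$.

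Suppose the two components of $k\in K$ lie within $\delta_1$ and $\delta_1/N$ of the identity, respectively. For $z\in\mathcal P_\mu$ these facts give
$$|kz-z|\lesssim\delta_1,\qquad|\zeta^\mu\cdot(kz-z)|\lesssim\delta_1^2.$$
All such $k$ therefore map $\mathcal P_\mu$ into one fixed dilate of $\mathcal P_\mu$. Since $K/K_0=S^{n_1-2}\times S^{n_2-1}$, we obtain
$$|K\mathcal P_\mu|\lesssim\delta_1^{-(n_1-2)}(N/\delta_1)^{n_2-1}\delta_1^{d+1}=N^{n_2-1}\delta_1^4.$$
Summing over the $O(\delta^{-2})$ indices $\mu$ proves (3.7).

**Step 4: conclusion.** On $\Omega$ use $\|\sum u_\nu\|_2\le1$, and off $\Omega$ use (3.5). This gives
$$\Big\|\sum_\nu u_\nu\Big\|_1\lesssim|\Omega|^{1/2}+N^{-\epsilon(M-d/2)}(N\delta)^{(d+1)/2}\sum_\nu c_\nu.$$
Since $\sum c_\nu\lesssim\delta^{(1-d)/2}$, the second term is $O(\delta)$ for large $M$. Together with (3.7), this proves (3.3) after renaming $\epsilon$. ∎

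## 4. Endpoint local smoothing

### 4.1. A level set estimate

The next lemma is a dual form of the density argument of [HNS]. Their density decomposition is replaced here by absorption of an operator norm. Note that $q_0-2=2/(\sigma-1)$.

**Lemma 4.1.** *Let $P,B$ be commuting bounded self-adjoint operators on $L^2(\mathbb R^d)$, with $\|B\|\le1$. Let $\mathcal V_t=e^{itP}B$, and let $I$ be a bounded interval. For $|t|\le|I|$, assume that the kernels of $\mathcal V_t$ and $\mathcal V_tB$ are $O(\langle t\rangle^{-\sigma})$, and are $O(\langle z-z'\rangle^{-M})$ when $|z-z'|\ge C|t|$.*

*Let $u(t)=e^{itP}u_0$, where $u_0=Bu_0\in L^2$, and suppose that*
$$\|u(t)\|^2_{L^2(\mathbb B(z,R))}\le R\qquad(t\in I,\ z\in\mathbb R^d,\ 1\le R\le1+|I|).$$
*Then $|u|\lesssim1$ on $I\times\mathbb R^d$. Moreover, $E=\{(t,z)\in I\times\mathbb R^d:|u|>\lambda\}$ satisfies*
$$\iint_E|\mathcal V_tf|^2\lesssim\lambda^{2-q_0}\|f\|_2^2,\qquad|E\cap\mathbf B|\lesssim\lambda^{-q_0}R,\tag{4.1}$$
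*for all $f\in L^2$ and all space-time balls $\mathbf B$ of radius $1\le R\lesssim1+|I|$. In particular, $|E|\lesssim\lambda^{-q_0}\|u_0\|_2^2$.*

*Proof.* The identity $u=Bu$ and the kernel bound at $t=0$ give $|u|\lesssim1$. We may therefore assume $\lambda\lesssim1$. Let $\Gamma\le|I|$ be the squared norm of the map $f\mapsto\mathbf 1_E\mathcal V_tf$.

Let $\mathbf B$ have radius $R$. Doubling it if necessary, assume its centre $(t_0,z_0)$ has $t_0\in I$. In $u(t)=\mathcal V_{t-t_0}u(t_0)$, split $u(t_0)$ into its parts inside and outside $\mathbb B(z_0,C'R)$. The first part has squared $L^2$ norm $O(R)$. The second contributes $O(R^{-M})$ pointwise on $\mathbf B$. Since $e^{-it_0P}$ is unitary,
$$\lambda^2|E\cap\mathbf B|\lesssim(1+\Gamma)R.\tag{4.2}$$

By the $TT^*$ identity, $\Gamma$ is the norm on $L^2(E)$ of the operator with kernel $(\mathcal V_{t-t'}B)(z,z')$. For $R_0\ge1$, split this kernel into three parts.

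- The part $|t-t'|\le R_0$ has norm at most $2R_0$, by the fixed-time $L^2$ bound.
- The part $|t-t'|>R_0$, $|z-z'|\ge C|t-t'|$ has norm $O(1)$, by Schur's test.
- In the rest, the piece $|t-t'|\sim R$ has norm $O(R^{1-\sigma}\lambda^{-2}(1+\Gamma))$, by Schur's test and (4.2).

Since $\sigma>1$, summation over dyadic $R$ yields
$$\Gamma\lesssim R_0+\lambda^{-2}R_0^{1-\sigma}(1+\Gamma).$$
Take $R_0$ to be a large multiple of $\lambda^{-2/(\sigma-1)}$ and absorb the last term. Then $\Gamma\lesssim\lambda^{2-q_0}$, which with (4.2) gives (4.1). The last assertion follows by taking $f=u_0$. ∎

### 4.2. Estimates for the three models

Put $X=1/h$, and magnify space and time by the factor $X$. Let $\mathcal U_t$ be the operator $U_{ht}$ in these coordinates, and keep the names $P,A,\tilde A,\varrho$ for the magnified objects. By (3.1), the kernel hypotheses of Lemma 4.1 hold with $B=\tilde A$ when $|I|\le s_0X$.

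We have the local bound
$$\|\mathcal U_tg\|^2_{L^2(\mathbb B(z,R))}\lesssim\mathcal ER\,\|g\|_\infty^2\tag{4.3}$$
in the following situations.

| Model | Times | Radii | $\mathcal E$ |
|---|---|---|---|
| (I) | $\langle t\rangle\sim T$, $\lvert t\rvert\le s_0X$ | $1\le R\lesssim T$ | $T^{d-1}$ |
| (II) | $\lvert t\rvert\le2X$ | $1\le R\le2X$ | $X^{d-1}$ |
| (III) | $\lvert t\rvert\le2T$, $T=NX$ | $1\le R\le2X$ | $T^{d-1}N^{-(n_1-4-\epsilon)}$ |

The last two lines restate Proposition 3.2. For the first, split $g$ along the shell $\{|\varrho(z,\cdot)-|t||\le CR\}$. This shell has volume $O(RT^{d-1})$, so the $L^2$ bound handles the part inside. By (3.2), the other part contributes $O(T^{(d-1)/2}R^{-M}\|g\|_\infty)$ pointwise.

**Proposition 4.2.** *Let $q_0<q<\infty$. There is $c>0$ such that, in models (I), (II) and (III) respectively,*
$$\|\langle t\rangle^{-\alpha_q}\mathcal U_tg\|_{L^q(|t|\le s_0X)}\lesssim\|g\|_q,\tag{4.4}$$
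$$\|\mathcal U_t\beta_1(D_y/\theta)g\|_{L^q(|t|\le2X)}\lesssim\theta^cX^{\alpha_q}\|g\|_q,\tag{4.5}$$
$$\|\mathcal U_tg\|_{L^q(|t|\le2NX)}\lesssim N^{-c}(NX)^{\alpha_q}\|g\|_q.\tag{4.6}$$
*The norms on the left are taken in space-time. Here $N\ge1$, $X^{-1/2}\le\theta\le1$, and $\beta_1\in C_c^\infty$ is fixed.*

*Proof.* **Case 1: models (II) and (III).** Let $I$ be an interval of admissible times with $|I|\le s_0X$, and let $|g|\le\mathbf 1_O$ with $|O|<\infty$. Apply Lemma 4.1 to a constant multiple of $\mathcal E^{-1/2}\mathcal U_tg$. It gives $|\mathcal U_tg|\lesssim\mathcal E^{1/2}$ and
$$\big|\{(t,z)\in I\times\mathbb R^d:|\mathcal U_tg|>\lambda\mathcal E^{1/2}\}\big|\lesssim\lambda^{-q_0}\mathcal E^{-1}|O|.$$
By Marcinkiewicz interpolation, $\|\mathcal U_tg\|_{L^q(I\times\mathbb R^d)}\lesssim\mathcal E^{1/2-1/q}\|g\|_q$.

In (III), adding $O(N)$ such intervals gives the operator norm bound
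$$(NX)^{\alpha_q}N^{1/q-(n_1-4-\epsilon)(1/2-1/q)}.$$
For small $\epsilon$, the last exponent is negative if $q>\frac{2(n_1-3)}{n_1-4}$. This number is at most $q_0$ because $n_1\ge5$. Hence (4.6) holds.

In (II), we get (4.5) without the factor $\theta^c$, for every $q>q_0$. Proposition 3.2 with $r=h$, together with $\mathcal U_t=\tilde A\,\mathcal U_t$, gives the $L^\infty$ bound $\theta^{n_2/2}X^{(d-1)/2}$. Interpolation gives (4.5).

**Case 2: model (I).** Here different time scales must be added, which we do as in [HNS]. Consider $t\ge0$; negative times are treated in the same way. For dyadic $T\ge1$ let $I_T=\{t\in[0,s_0X]:T\le1+t<2T\}$. For $|g|\le\mathbf 1_O$ put
$$E_T=\{(t,z)\in I_T\times\mathbb R^d:|\mathcal U_tg|>\lambda T^{(d-1)/2}\},\qquad\mathfrak m=\sum_TT^{d-1}|E_T|<\infty.$$
Lemma 4.1 applies on each $I_T$. It gives $|\mathcal U_tg|\lesssim\langle t\rangle^{(d-1)/2}$. By interpolation with the measure $\langle t\rangle^{d-1}dt\,dz$, it remains to show that $\mathfrak m\lesssim\lambda^{-q_0}|O|$ for $\lambda\lesssim1$.

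Set $R_0=\lambda^{2-q_0}$, so that $R_0^\sigma=\lambda^{-q_0}$, and define
$$v_T=T^{(d-1)/2}\int\mathcal V_t^*\big[\mathbf 1_{E_T}(t,\cdot)\operatorname{sgn}\mathcal U_tg\big]\,dt.$$
Then $\lambda\mathfrak m\le\langle Ag,\sum v_T\rangle\le|O|^{1/2}\|\sum v_T\|_2$. So it is enough to prove
$$\Big\|\sum_Tv_T\Big\|_2^2\lesssim R_0\,\mathfrak m.\tag{4.7}$$

The sum over $T\le R_0$ satisfies this bound by the Cauchy–Schwarz inequality in $t$. By (4.1), $\|v_T\|_2^2\lesssim R_0T^{d-1}|E_T|$, which handles pairs of comparable scales.

Let $R_0<T'\le T/8$ and fix $(t,z)\in E_T$. By (3.2), the kernel of $\mathcal V_t\mathcal V_{t'}^*$, for $t'\in I_{T'}$, is
$$O\big(T^{-(d-1)/2}\langle(\varrho(z,z')-t)/T'\rangle^{-M}\big).$$
For $j\ge1$, the set $I_{T'}\times\{|\varrho(z,\cdot)-t|\le jT'\}$ is covered by $O(j^d(T/T')^{d-1})$ balls of radius $T'$. By (4.1), each meets $E_{T'}$ in measure $O(R_0^\sigma T')$. Consequently,
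$$|\langle v_T,v_{T'}\rangle|\lesssim|E_T|\,(T')^{\frac{d-1}2}(T/T')^{d-1}R_0^\sigma T'\le T^{d-1}|E_T|\,R_0^\sigma(T')^{1-\sigma}.$$
Summing over $T'>R_0$ and then over $T$ proves (4.7). ∎

### 4.3. Proof of Theorem 1.3

We may assume $0\le\chi\le1$. The dilation $(x,y)\mapsto(Xx,X^{\varkappa+1}y)$ conjugates $G$ to $h^2G$, where $h=1/X$. After the magnification of §4.2, the resulting coordinates are $(t,x,X^{-\varkappa}y)$. This linear change preserves operator norms on $L^q$. Let $C_0=2/s_0$, with $s_0$ taken from model (I).

**Case 1: $|x|\ge C_0\langle t\rangle$.** If $X\le|x|<2X$, then $|t|\le s_0X$. By (2.2), we may replace $G$ by model (I) and restrict $g$ to $X/4\le|x|\le4X$, with an error $O(X^{-M})\|g\|_q$. Apply (4.4) and sum the $q$-th powers over dyadic $X$. The shells have bounded overlap, so this gives the required bound.

**Case 2: $|x|<C_0\langle t\rangle$.** Let $\beta_0\in C_c^\infty$ be radially decreasing and equal to $1$ on a large ball. For dyadic $X\ge1$ put
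$$\Sigma_X=\beta_0(X^\varkappa D_y),\qquad\Pi_X=\Sigma_X-\Sigma_{2X}.$$
Since $G\ge c|D_y|^{2/(\varkappa+1)}$, we have $W_t=W_t\Sigma_1$. Let $\tilde\Pi_X$ be a similar annular multiplier with $\Pi_X\tilde\Pi_X=\Pi_X$. Interpolation between $L^2$ and $L^\infty$ gives
$$\sum_X\|\tilde\Pi_Xg\|_q^q\lesssim\|g\|_q^q.\tag{4.8}$$

For dyadic $T\ge1$ let $\mathcal R_T=\{T\le\langle t\rangle<2T,\ |x|\le2C_0T\}$. On this set write
$$W_t=\sum_{1\le X<T}W_t\Pi_X+W_t\Sigma_T.\tag{4.9}$$
The terms of the sum are instances of (III), with $N=T/X$. By (2.2), the last term can be replaced by model (II) with $h=1/T$, up to an error $O(T^{-M})$.

In that model, split
$$\Sigma_T=\sum_{T\le X<X_T}\Pi_X+\Sigma_{X_T},$$
where $X_T$ is the largest dyadic number with $(T/X_T)^\varkappa\ge T^{-1/2}$. Apply (4.5) with $\theta=(T/X)^\varkappa$, using a cut-off whose $\beta$ equals $1$ on $\operatorname{supp}\beta_0$. Together with (4.6), this gives
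$$T^{-\alpha_q}\|W_tg\|_{L^q(\mathcal R_T)}\lesssim\sum_X\min\Big(\frac XT,\frac TX\Big)^c\|\tilde\Pi_Xg\|_q+T^{-c}\|g\|_q.$$
Young's inequality and (4.8) bound the $\ell^q$ norm in $T$ by $C\|g\|_q$. ∎

### 4.4. An improvement for local averages

Write
$$\mathcal A_Ru(z)=\Big(\frac1{|B(z,R)|}\int_{B(z,R)}|u|^2\Big)^{1/2},$$
using the control balls of $G$.

**Proposition 4.3.** *For $q_0<q<\infty$ there is $c>0$ such that, for $R\ge1$,*
$$\Big(\int_{|t|\ge R}\|\mathcal A_RW_tg\|_q^q\,\langle t\rangle^{-q\alpha_q}dt\Big)^{1/q}\lesssim R^{-c}\|g\|_q.$$

*Proof.* By doubling, $\mathcal A_R$ is uniformly bounded on $L^q$. Theorem 1.3 therefore gives the estimate with $c=0$, for all $q>q_0$. By interpolation it suffices to prove
$$\|\mathcal A_RW_tg\|_\infty\lesssim R^{-1/4}T^{(d-1)/2}\qquad(R\le|t|\sim T,\ \|g\|_\infty\le1).$$
By the description of balls in §2.1, it is enough to bound the root mean square of $W_tg(\cdot,y)$ over $\mathbb B(x,R)$, uniformly in $(x,y)$.

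Such a ball meets $O(1)$ of the shells in Case 1 of §4.3. On its remaining part use (4.9). The errors are $O(T^{-M})$. Each model term $u$ satisfies $u=\tilde Au$ and (4.3), in coordinates that leave $x$ unchanged. By the decay of the kernel of $\tilde A$, (4.3) also bounds the integral of $|u(\cdot,y)|^2$ over an $x$-ball of the same radius. Hence the root mean square in question is
$$O\big(\mathcal E^{1/2}\min(R,X)^{-(n_1-1)/2}\big).$$

For (I) and (II) we have $R\lesssim X$ and $\mathcal E\sim T^{d-1}$, which suffices. For (III), $\mathcal E^{1/2}\lesssim T^{(d-1)/2}N^{-1/3}$ and $\min(R,X)\gtrsim\max(1,R/N)$. The term is therefore $O(T^{(d-1)/2}R^{-1/4}N^{-1/12})$, which sums over dyadic $N$. ∎

## 5. Multiplier results

### 5.1. Proof of Theorem 1.2

The spectral measure of $G$ is absolutely continuous, since its fibre eigenvalues are positive multiples of $|\eta|^{2/(\varkappa+1)}$. Thus $F$ may be changed on null sets.

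**(1) implies (2).** This is the transplantation argument of [KST], used for $\varkappa=1$ in [MS]. By homogeneity, $\|F(\tau\sqrt G)\|_{p\to p}$ does not depend on $\tau$. Averaging in $\tau$ against an approximate identity gives functions $F^\epsilon$, continuous on $(0,\infty)$, with no larger multiplier norm. They converge to $F$ boundedly and almost everywhere.

An affine change of variables conjugates $G$ to
$$G^{(j)}=-\Delta_x-|e_1+x/j|^{2\varkappa}\Delta_y.$$
As $j\to\infty$, these operators converge to $-\Delta$ on its core $C_c^\infty$, hence in the strong resolvent sense. Since $0$ is not an eigenvalue of $-\Delta$, we get $F^\epsilon(\sqrt{G^{(j)}})\to F^\epsilon(\sqrt{-\Delta})$ strongly on $L^2$. Fatou's lemma, as $j\to\infty$ and then $\epsilon\to0$, gives
$$\|F(\sqrt{-\Delta})\|_{p\to p}\le\|F(\sqrt G)\|_{p\to p}.$$

**(2) implies (3).** This is contained in Theorem 1.1.

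**(3) implies (1).** Normalise the supremum in (3) to be $1$. By duality it suffices to prove boundedness on $L^q$, where $q=p'$. We combine the frequency scales by a tent space inequality, which plays the role of the atomic decomposition in [HNS].

Put $F_k=\varphi F(2^k\cdot)$. Since $q\alpha_q>1$, Hölder's inequality gives $\|\widehat{F_k}\|_1\lesssim1$. Take a real $\chi\in C_c^\infty((0,\infty))$ equal to $1$ on $[1/2,2]$, and let $\chi_k=\chi(2^{-k}\sqrt G)$. For $f,g\in C_c^\infty$ put $g_k=\chi_kg$, $f_k=\chi_k^2f$ and
$$u_k=F_k(2^{-k}\sqrt G)g=\frac1\pi\int\widehat{F_k}(t)\cos(2^{-k}t\sqrt G)\chi_kg_k\,dt.\tag{5.1}$$
Then $\langle F(\sqrt G)g,f\rangle=\sum_k\langle u_k,f_k\rangle$.

The inequality of Coifman, Meyer and Stein [CMS, Theorem 1], valid on doubling spaces [Am], states that
$$\sum_k\int|u_kf_k|\lesssim\int\mathcal C\,\mathcal S,$$
where
$$\mathcal C=\sup_i\Big(\sum_{k\ge i}(\mathcal A_{2^{-i}}u_k)^2\Big)^{1/2},\qquad\mathcal S=\Big(\sum_k(\mathcal A_{2^{-k}}f_k)^2\Big)^{1/2}.$$
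Let $\mathcal M$ be the Hardy–Littlewood maximal operator for the control balls. The kernel bound in §2.1 gives $\mathcal A_{2^{-k}}f_k\lesssim\mathcal M(\chi_kf)$. By the Fefferman–Stein inequality and (2.1), $\|\mathcal S\|_p\lesssim\|f\|_p$. It remains to show that $\|\mathcal C\|_q\lesssim\|g\|_q$.

For $j\ge0$, let $u_{k,j}$ be the part of (5.1) with $|t|\ge2^j$. If $k=i+j$, finite propagation speed and $\|\widehat{F_k}\|_1\lesssim1$ give
$$\mathcal A_{2^{-i}}(u_k-u_{k,j})\lesssim\mathcal A_{2^{1-i}}(\chi_kg_k).$$
Hence
$$\mathcal C\lesssim\Big[\mathcal M\Big(\sum_k|\chi_kg_k|^2\Big)\Big]^{1/2}+\sum_{j\ge0}\Big(\sum_k(\mathcal A_{2^{j-k}}u_{k,j})^q\Big)^{1/q}.$$
The first term has $L^q$ norm $O(\|g\|_q)$, by (2.1) and $q>2$.

For the second, rescale to $k=0$ and apply Minkowski's inequality, Hölder's inequality in $t$, and Proposition 4.3. This gives
$$\|\mathcal A_{2^{j-k}}u_{k,j}\|_q\lesssim2^{-cj}\|F_k\|_{\mathcal K_p}\|g_k\|_q.$$
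Since $\sum_k\|g_k\|_q^q\lesssim\|g\|_q^q$ by (2.1), summation in $k$ and $j$ finishes the proof. ∎

### 5.2. Proofs of Corollaries 1.4 and 1.5

Take a real $\chi$ equal to $1$ on $[1/2,2]$.

*Proof of Corollary 1.4.* By scaling, let $R=1$. Write $(1-\lambda^2)_+^\nu=F_0+F_1$ for $\lambda\ge0$, where $F_0\in C_c^\infty(\mathbb R)$ is even and $F_1$ is supported in $[1/2,1]$. The operator $F_0(\sqrt G)$ is bounded on $L^p$. Also $|\widehat{F_1}(t)|\lesssim\langle t\rangle^{-\nu-1}$, so
$$k(t):=\langle t\rangle^{-(d-1)/2}\widehat{F_1}(t)=O(\langle t\rangle^{-d/p}).$$

Let $d\mu=\langle t\rangle^{d-1}dt\,dz$. By the dual of Theorem 1.3, the operator
$$\mathcal W\psi=\int\langle t\rangle^{(d-1)/2}W_t\psi(t,\cdot)\,dt$$
maps $L^r(\mu)$ to $L^r$ for all $1<r<p_0$. By real interpolation it maps $L^{p,\infty}(\mu)$ to $L^{p,\infty}$. Now $2\pi F_1(\sqrt G)f=\mathcal W(k\otimes f)$, and Fubini's theorem gives $\|k\otimes f\|_{L^{p,\infty}(\mu)}\lesssim\|f\|_p$. ∎

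*Proof of Corollary 1.5.* Let $p=q'$. By Fourier inversion in $\lambda$ and Hölder's inequality,
$$|m(z,\sqrt G)g(z)|\lesssim\|m(z,\cdot)\|_{\mathcal K_p}\Big(\int|W_tg(z)|^q\langle t\rangle^{-q\alpha_q}dt\Big)^{1/q}.$$
Theorem 1.1 bounds the first factor by $C\sup_{z_0}\|m(z_0,\sqrt{-\Delta})\|_{q\to q}$. Theorem 1.3 bounds the $L^q$ norm of the second. ∎
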